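# The exact moment of the rigidity transition in random graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix d ≥ 2 and add random edges one at a time to n generic points in ℝ^d. We identify the exact step at which a giant rigid component appears: it is the first step at which the (d+1)-core satisfies Maxwell's edge count. Before that step, no rigid subgraph has more than three vertices. From that step on, the giant rigid component is exactly the ((d+1)+d)-core. The step has Gaussian fluctuations of order √n. This proves conjectures of Kasiviswanathan, Moore and Theran and of Lew, Nevo, Peled and Raz in a hitting-time form. We also prove the conjecture of Krivelevich, Lew and Michaeli that a random k-regular graph is rigid in ℝ^d for every k ≥ 2d.

## 1. Introduction

Fix d ≥ 2 and put $D=\binom{d+1}2$. The words *rigid*, *independent*, *circuit*, *rank* r(G) and *closure* cl(G) refer to the generic d-dimensional rigidity matroid. A graph on v ≥ d+1 vertices is rigid if its rank is dv − D. A smaller graph is rigid if it is complete. "W.h.p." means with probability tending to 1 as n → ∞.

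The *core* K(G) is the largest subgraph of minimum degree at least d+1. The *extended core* K⁺(G), or ((d+1)+d)-core, is the induced subgraph obtained from the core by repeatedly adding vertices with at least d neighbours in the current set.

Write $\pi_j(\nu)=\Pr(\mathrm{Po}(\nu)=j)$ and $\psi_j(\nu)=\Pr(\mathrm{Po}(\nu)\ge j)$. Define μ > 0, q and $c_d$ by
$$\mu\psi_d(\mu)=2d\,\psi_{d+1}(\mu),\qquad q=\psi_d(\mu),\qquad c_d=\mu/q .$$
The constant $c_d$ is the d-orientability threshold [4, 6]. For example, $c_2\approx3.588$ and $c_3\approx5.755$.

### Previous results

**In the plane.** Kasiviswanathan, Moore and Theran [13] proved that for fixed $c<c_2$, w.h.p. all rigid components of G(n,c/n) have at most three vertices. For fixed $c>c_2$, they proved that a unique giant rigid component covers a 1−o(1) fraction of K⁺. They conjectured that all of K⁺ is rigid. Barré, Lelarge and Mitsche [1] determined the size of K⁺.

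**In every dimension.** Lew, Nevo, Peled and Raz [16] conjectured that the transition is at $c_d$ and that all of K⁺ is rigid above it. Krivelevich, Lew and Michaeli [14, 15] found a giant rigid subgraph for sufficiently large c.

The strongest result to date is due to Peled [18]. For fixed $c<c_d$, he proved that G(n,c/n) is w.h.p. independent and has no rigid subgraph on more than three vertices. For fixed $c>c_d$, he determined the rank up to o(n) and showed that the *closure* has a clique containing all but o(n) vertices of K⁺. As he points out, for d ≥ 3 this does not imply that the graph has any giant rigid subgraph.

**Regular graphs.** It was conjectured in [14] that a random k-regular graph is w.h.p. rigid for all k ≥ 2d. This was proved for d = 2 in [9] and for k ≥ 501d in [15]. For all k ≥ 2d, the rank is known to be dn − o(n) [18].

### New results

Let $G_0,G_1,\dots$ be the random graph process on [n], which adds one uniformly random new edge at each step. Put $K_m=K(G_m)$ and $K_m^+=K^+(G_m)$. Let
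$$\tau=\min\{m:\ K_m\neq\emptyset\ \text{ and }\ e(K_m)\ge d\,v(K_m)-D\}.$$

**Theorem 1.** *For every fixed d ≥ 2, w.h.p. all of the following hold.*

1. *For every m < τ, the graph $G_m$ is independent and has no rigid subgraph on more than three vertices.*
2. *The graph $G_\tau$ is independent, and $K_\tau^+$ is minimally rigid with (q+o(1))n vertices.*
3. *For every m ≥ τ, both $K_m$ and $K_m^+$ are rigid, every rigid subgraph of $G_m$ on more than three vertices lies in $K_m^+$, and*
$$r(G_m)=m-e(K_m)+d\,v(K_m)-D.$$

*Moreover, $(\tau-c_dn/2)/\sqrt n$ converges in distribution to $N(0,\sigma_d^2)$, where $\sigma_d>0$ is given in (7).*

In particular, for $c>c_d$ the giant rigid component of G(n,c/n) exists and equals K⁺ w.h.p., as conjectured in [13, 16]. Theorem 1 also removes the o(n) error from the rank and covers the critical window. It improves on the earlier results already for d = 2.

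**Theorem 2.** *For fixed d ≥ 2 and k ≥ 2d, a uniformly random k-regular graph on n vertices (kn even) is w.h.p. rigid in ℝ^d.*

The bound 2d is optimal, by counting edges.

### Method

We study large cliques in the closure, an idea from [16]. For d ≥ 3, such a clique can be held rigid entirely by edges outside it. The main new step is an encoding argument showing that this is extremely unlikely in a random graph (Section 3). We then show that a large clique contains almost all of the core (Section 4), and hence all of it (Section 5). Finally, we show that no circuit appears before the first large clique (Section 6). The proofs do not use the results of [13] or [18].

## 2. Preliminaries

We identify graphs on [n] with their edge sets and put $N=\binom n2$.

### 2.1 Rigidity

We use four standard facts. See [20] for the first three and [2] for the last.

- **(R1)** If deg(v) ≤ d, then r(G) = r(G−v) + deg(v). Hence circuits have minimum degree at least d+1, and adding a vertex of degree at least d preserves rigidity.
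- **(R2)** A *1-extension* preserves rigidity. This operation deletes an edge xy and adds a new vertex joined to x, y and d−1 other vertices.
- **(R3)** The union of two rigid graphs with at least d common vertices is rigid.
- **(R4)** A complete bipartite graph with both sides of size at least $s_0=\binom{d+2}2$ is rigid.

A *cluster* of G is the vertex set of a maximal clique of cl(G). A vertex set A is *sealed* if every vertex outside A has at most d−1 neighbours in A. Every rigid subgraph lies in a cluster. By (R1) and (R3), clusters are sealed, and distinct clusters share at most d−1 vertices.

Deleting vertices of degree at most d until the core K is reached gives
$$r(G)=r(K)+e(G)-e(K).\tag{1}$$
The same deletions can be made after completing V(K) to a clique. Comparing the two identities shows that **a nonempty core contained in a cluster is rigid**.

### 2.2 The constants

Put
$$h(\nu)=\psi_d(\nu)e^{\nu/2}\nu^{-d},\qquad \lambda(\nu)=\frac{d\pi_d(\nu)}{\psi_d(\nu)}.$$
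Differentiation gives
$$(\log h)'=\frac12-\frac{d\psi_{d+1}}{\nu\psi_d}=\frac12-\frac{d-\lambda}{\nu},\qquad \Big(\frac{\nu}{\psi_d}\Big)'=\frac{1-\lambda}{\psi_d}.\tag{2}$$
The ratio $\nu\psi_d/\psi_{d+1}$ is the mean of Po(ν) conditioned to be at least d+1. It increases strictly from d+1 to ∞. Thus μ is well defined and is the unique minimizer of h.

Next,
$$1/\lambda(\nu)=\int_0^1t^{d-1}e^{\nu(1-t)}\,dt.$$
So λ is decreasing, and Jensen's inequality gives λ(2d−2) < 1. By (2), $(\log h)'(2d-2)<0$. Hence μ > 2d−2 and λ(μ) < 1.

Fix $\mu_-<\mu$ with $\lambda(\mu_-)<1$, and put $c_-=\mu_-/\psi_d(\mu_-)$. The function $\nu/\psi_d(\nu)$ is strictly increasing on $[\mu_-,\infty)$, so $c_-<c_d$. Denote its inverse by μ(c), for $c\ge c_-$.

### 2.3 Random graphs

For a vertex set U, let $f(U)=e(G[U])-d|U|$, and let $\Phi(G)=\max_U f(U)$. The function f is supermodular:
$$f(U\cup W)+f(U\cap W)\ge f(U)+f(W).$$

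We use the following known facts.

- **(G1)** For every C there is $\delta_0>0$ such that w.h.p. every nonempty set of $s\le\delta_0n$ vertices spans fewer than 6s/5 edges of $G_{\lfloor Cn\rfloor}$. For fixed $s_1$, w.h.p. no set of $s\le s_1$ vertices spans more than s of its edges. W.h.p. $G_{\lceil n\log n\rceil}$ has minimum degree at least d+1 and contains no *diamond* (four vertices with five edges). These are standard first-moment estimates; see [12].

- **(G2)** [19, 5] If $2m/n\to c\ge c_-$ and ν = μ(c), then w.h.p. $K_m$ has $\psi_{d+1}(\nu)n+o(n)$ vertices, $\nu\psi_d(\nu)n/2+o(n)$ edges, and $\pi_{d+1}(\nu)n+o(n)$ vertices of degree d+1. Given its vertex set and degrees, $K_m$ is uniformly distributed.

- **(G3)** [11, Theorem 1.2] In the same setting, with $\nu_n=\mu(2m/n)$, the vector
$$n^{-1/2}\big(v(K_m)-\psi_{d+1}(\nu_n)n,\ e(K_m)-\nu_n\psi_d(\nu_n)n/2\big)$$
converges in distribution to a centred Gaussian vector $(Z_v,Z_e)$ with nonsingular covariance depending only on c and d.

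- **(G4)** [4, 6] If $2m/n\to c<c_d$, then w.h.p. $G_m$ is d-orientable, that is, $\Phi(G_m)=0$.

The estimates in (G2) hold simultaneously for all $c_-n/2\le m\le Cn$. Indeed, the numbers of core vertices, core edges and core vertices of degree at least d+2 are monotone in m, and their limits are continuous in c.

In particular, $f(V(K_m))=n\varphi(2m/n)+o(n)$ uniformly in this range, where $\varphi(c)=\nu\psi_d(\nu)/2-d\psi_{d+1}(\nu)$ and ν = μ(c). The derivative of this expression in ν is $\psi_d(1-\lambda)/2$. Hence, by (2),
$$\varphi(c_d)=0,\qquad \varphi'(c_d)=q^2/2.\tag{3}$$

## 3. Clusters are almost spanned by their own edges

Let $\mathrm{thin}_\theta(G)$ be the set of pairs in cl(G) that lie in no cluster of size at least θn. This set depends only on cl(G).

**Lemma 3.** *For every ε > 0 and every sufficiently small θ > 0, if n is large then $|\mathrm{thin}_\theta(G)|\le\varepsilon n^2$ for all graphs G on [n].*

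*Proof.* By convexity, a graph with more than εn² edges has $s_0$ vertices with at least
$$n\binom{2\varepsilon n}{s_0}\Big/\binom n{s_0}\ge\varepsilon^{s_0}n$$
common neighbours. By (R4), such a complete bipartite subgraph of cl(G) lies in a cluster. So any $\theta\le\varepsilon^{s_0}$ works. ∎

**Lemma 4.** *For all C, γ, L > 0 there is θ > 0 such that, for large n and every m ≤ Cn, the graph $G=G_m$ has the following properties with probability at least $1-e^{-Ln}$.*

*(a) Every cluster A satisfies $r(G[A])\ge d|A|-\gamma n$. In particular, f(A) ≥ −γn.*

*(b) If no cluster has size at least θn, then cl(G) has maximum degree at most γn.*

*Proof.* Let ε > 0 be small, take θ ≤ γ/d as in Lemma 3, and put $\ell=\lceil\gamma n/2\rceil$. Let $\mathcal Z$ be the family of all cliques and all stars on [n], viewed as edge sets. Then $|\mathcal Z|\le(n+1)2^n$.

Put $H=G\setminus\mathrm{thin}_\theta(G)$. Call G *exceptional* if some $Z\in\mathcal Z$ satisfies
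$$Z\subseteq\mathrm{cl}(G)\quad\text{and}\quad r(H\cup Z)\ge r(H)+\ell .$$

Suppose this happens. The set G∖H has at least r(G) − r(H) edges. Only r(G) − r(H∪Z) of them are needed to extend H∪Z to a set spanning cl(G). So there is a set Y ⊆ G∖H of ℓ edges with
$$\mathrm{cl}\big((G\setminus Y)\cup Z\big)=\mathrm{cl}(G).$$
Thus Z and G∖Y determine $\mathrm{thin}_\theta(G)$, which is a set of at most εn² pairs containing Y. Counting the triples (Z, G∖Y, Y) gives
$$\Pr(G\text{ exceptional})\le|\mathcal Z|\,\frac{\binom N{m-\ell}}{\binom Nm}\,\frac{(\varepsilon n^2)^\ell}{\ell!}\le|\mathcal Z|\binom m\ell\Big(\frac{\varepsilon n^2}{N-m}\Big)^{\ell}\le(n+1)2^{(C+1)n}(3\varepsilon)^{\gamma n/2}.$$
For small ε this is at most $e^{-Ln}$.

Now let G be non-exceptional. Under the hypothesis of (b), H is empty. Since stars are independent, (b) follows.

Part (a) is trivial if |A| < θn, so suppose |A| ≥ θn. There are at most 2/θ clusters this large, because they pairwise share fewer than d vertices. Each edge of H′ = H∖G[A] lies in one of these clusters other than A. Hence the edges of H′ touch only O(1) vertices of A.

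A vector lying in the row spaces of the rigidity matrices of both H′ and $\binom A2$ is supported on these O(1) vertices. The two row spaces therefore meet in dimension O(1). It follows that
$$r\Big(H\cup\binom A2\Big)\ge r(H')+d|A|-O(1),\qquad r(H)\le r(H')+r(G[A]).$$
Taking $Z=\binom A2$ gives $d|A|-r(G[A])\le\ell+O(1)\le\gamma n$. ∎

## 4. A large cluster contains almost all of the core

With n understood, call a graph F *γ-tight* if f(V(F)) ≥ −γn and Φ(F) ≤ γn.

**Lemma 5.** *For all δ, η > 0 there is γ > 0 such that w.h.p. the following holds for all $m\le c_dn$. If A is sealed in $G_m$, |A| ≥ δn, and $G_m[A]$ is γ-tight, then*
$$\big||A|/n-q\big|\le\eta\quad\text{and}\quad|2m/n-c_d|\le\eta.$$

We bound the probability of tightness by embedding in a larger random graph, as is done for connectivity in [17]. The constant h(μ) that appears equals the growth constant of minimally rigid graphs found by Gruda and Peled [7].

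*Proof.* Let t(a,p) be the probability that G(a,p) is γ-tight. We first show that, for every ε > 0, if γ is small and n is large then
$$t(a,\mu/a)\le q^ae^{\varepsilon n}\qquad\text{for }\delta n\le a\le n.\tag{4}$$

Let $n'=\lfloor a/q\rfloor$ and Γ = G(n′, μ/a). Given an a-set A, repeatedly delete vertices outside A whose current degree is at most d. Let R be the set of surviving vertices outside A. Call A *special* if it is sealed, Γ[A] is γ-tight, and |R| ≤ γn.

*Step 1: every graph has at most $e^{\varepsilon n/2}$ special sets.* Let A be special. We construct a nonnegative integer weight function w on A, of total weight at most 2γn, such that A maximizes f(U) + w(U) over U ⊆ A.

Start with w = 0. By supermodularity, maximizers are closed under union. So if A is not a maximizer, some vertex of A lies in no maximizer. Increase its weight by one. The maximum is unchanged, and the value at A rises by one. The initial gap is at most 2γn, so this gives the required w. Extend w by zero outside A.

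Now let U be disjoint from R and not contained in A. Remove the vertices of U∖A in their order of deletion. Each takes at most d edges from Γ[U], and the last takes at most d−1 because A is sealed. Hence f(U) < f(U∩A).

So A is the unique largest maximizer of f + w among sets disjoint from R. In particular, the pair (w,R) determines A. For small γ there are at most $e^{\varepsilon n/2}$ such pairs.

*Step 2: conditional on a fixed set A being sealed, $\mathbb E|R|=o(n)$.* Under this conditioning, the numbers of neighbours in A of the outside vertices are independent. They converge in law to J, a Po(μ) variable conditioned to be less than d. The graph Γ−A is independent of these numbers and converges locally to a Poisson Galton–Watson tree of mean $c_d-\mu=c_d(1-q)$.

Perform the deletions in parallel rounds. On the tree, let $y_i$ be the probability that a vertex survives i rounds when it has a parent that is never deleted. Then $y_0=1$ and
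$$y_{i+1}=\Pr\big(J+\mathrm{Po}((c_d-\mu)y_i)\ge d\big).$$
Put $\nu_i=\mu+(c_d-\mu)y_i$. Then $(1-q)y_{i+1}=\psi_d(\nu_i)-q$, so $\nu_{i+1}=c_d\psi_d(\nu_i)$. Since $c_d\psi_d(\nu)<\nu$ for ν > μ, we get $\nu_i\to\mu$ and $y_i\to0$. For every fixed i, an outside vertex belongs to R with probability at most $y_i+o(1)$. This proves Step 2.

*Step 3: proof of (4).* Neither R nor the event that A is sealed depends on Γ[A]. Taking the expected number of special sets, and using Markov's inequality for |R|, gives
$$e^{\varepsilon n/2}\ge\frac12\binom{n'}a\,t(a,\mu/a)\,(1-q+o(1))^{n'-a}=t(a,\mu/a)\,q^{-a}e^{o(n)}.$$
This proves (4).

*Step 4: a first moment.* Take γ < δ. Then A spans at least δn edges, so we may assume m ≥ δn. Put p = m/N, c = 2m/n, α = a/n and ν = ap = cα + o(1). The numbers c, α and ν range over compact subsets of (0,∞).

A γ-tight graph on a vertices has between da − γn and da + γn edges. Changing the edge probability in (4) therefore gives, for small γ,
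$$t(a,p)\le t(a,\mu/a)\Big(\frac\nu\mu\Big)^{da}e^{(\mu-\nu)a/2+O(\gamma n)}\le\Big(\psi_d(\nu)\frac{h(\mu)}{h(\nu)}\Big)^ae^{2\varepsilon n}.$$
The expected number of sealed a-sets inducing a γ-tight graph in G(n,p) is thus at most
$$\binom na\psi_d(\nu)^a(1-\psi_d(\nu))^{n-a}\Big(\frac{h(\mu)}{h(\nu)}\Big)^ae^{2\varepsilon n+o(n)}\le e^{-nI(\alpha,c)+3\varepsilon n},$$
where we used Hoeffding's inequality and put
$$I(\alpha,c)=2\big(\alpha-\psi_d(c\alpha)\big)^2+\alpha\log\frac{h(c\alpha)}{h(\mu)}.$$

The function I is continuous and nonnegative. It vanishes only when cα = μ and α = q, that is, at $(q,c_d)$. By compactness, for small ε the expectation is exponentially small whenever |α−q| > η or $|c-c_d|>\eta$. Conditioning on exactly m edges, and summing over a and m, costs only a polynomial factor. ∎

Put $m_1=\lceil c_dn/2+n^{2/3}\rceil$.

**Proposition 6.** *Fix θ > 0. W.h.p., uniformly over $m\le m_1$, if $G_m$ has a cluster A of size at least θn, then $m=c_dn/2+o(n)$ and $|V(K_m)\setminus A|=o(n)$.*

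*Proof.* Adding an edge raises Φ by at most one. So (G4) gives $\Phi(G_m)\le\Phi(G_{m_1})=o(n)$. Lemma 4(a), with a union bound over m and with γ arbitrarily small, gives f(A) ≥ −o(n). Since A is sealed, Lemma 5 yields |A| = qn + o(n) and $m=c_dn/2+o(n)$.

By (3), it follows that $f(V(K_m))=o(n)$. Supermodularity gives
$$f(A\cup V(K_m))\ge f(A)+f(V(K_m))-\Phi(G_m)\ge-o(n).$$
Enlarge $A\cup V(K_m)$ to a sealed set A′ by repeatedly adding vertices with at least d neighbours in it. This does not decrease f. Lemma 5 therefore gives |A′| = qn + o(n) as well, so |A′∖A| = o(n). ∎

## 5. From almost all of the core to all of it

**Lemma 7.** *Let G be a diamond-free graph with nonempty core K, and let A be a cluster with |A| > d. Suppose that every component of K−A has at most as many edges as vertices. Then V(K) ⊆ A, and so K is rigid.*

*Proof.* Suppose K−A is nonempty. Since A is sealed, K−A has minimum degree at least two. Any component is therefore a cycle $v_1\dots v_s$, and the set $N_i$ of neighbours of $v_i$ in A has size exactly d−1.

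We cannot have $N_1=N_2=N_3$, since that would give a diamond. Reversing the cycle if necessary, choose $x\in N_2\setminus N_1$. Starting from the complete graph on A, do the following.

1. Add $v_1$, joined to $N_1\cup\{x\}$.
2. Add $v_3$, joined to $N_3\cup\{v_1\}$.
3. Delete $v_1x$ and add $v_2$, joined to $N_2\cup\{v_1,v_3\}$.
4. For i = 4, …, s, delete $v_{i-1}v_1$ and add $v_i$, joined to $N_i\cup\{v_{i-1},v_1\}$.

By (R1) and (R2), the result is rigid. It is a subgraph of cl(G), which contradicts the maximality of A. ∎

A *trap* in a graph F is a connected vertex set S that spans more than |S| edges, and in which every vertex has at most d−1 neighbours in F−S. A component violating the hypothesis of Lemma 7 is a trap in K. The component of G−A containing it is a trap in G.

The next lemma uses λ < 1. For d = 2, λ is the initial branching ratio in the analysis of [13].

**Lemma 8.**

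*(a) For every C there is η > 0 such that w.h.p. no $K_m$ with $c_-n/2\le m\le Cn$ has a trap of size at most ηn.*

*(b) For large C, the probability that some $G_m$ with m ≥ Cn has a trap of size at most n/2 is $O(C^2e^{-C/16})$.*

*Proof.* (a) Fix ρ with $\lambda(\mu_-)<\rho<1$. Write $M=e(K_m)$, and let $n_{d+1}$ be the number of vertices of degree d+1 in $K_m$. W.h.p., for all m in the range,
$$M=\Theta(n),\qquad \binom{d+1}2n_{d+1}\le\rho M,\qquad\sum_v\deg_{K_m}(v)^2=O(n).$$
The first two statements follow from (G2). The third holds already for the degrees in $G_{\lfloor Cn\rfloor}$.

Fix m and condition on such a degree sequence. The last bound implies that the configuration model is simple with probability bounded away from zero [10]. So we may work in that model.

Consider traps with s vertices and s+j edges, where 1 ≤ j ≤ s. Suppose a vertex v has i half-edges inside the trap. Then i ≥ 2 and deg(v) ≤ i+d−1. If i = 2, this forces deg(v) = d+1. In general there are at most $\binom{i+d-1}i\le d^i$ choices of these half-edges.

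The values i−2 sum to 2j over the trap, and the core has at most M vertices. Hence, for any 0 < y ≤ 1/(2d), the number of choices of the vertices and their internal half-edges is at most
$$\frac{y^{-2j}}{s!}\Big(\rho M+M\sum_{i\ge3}d^iy^{i-2}\Big)^s\le\frac{y^{-2j}}{s!}\big((\rho+2d^3y)M\big)^s.$$

A given set of 2t half-edges is paired within itself with probability
$$\prod_{i=0}^{t-1}\frac{2t-1-2i}{2M-1-2i}\le\binom Mt^{-1}.$$
Taking t = s+j ≤ 2s, the expected number of these traps is at most
$$\Big(\frac{(\rho+2d^3y)M}{M-2s}\Big)^s\Big(\frac{2s}{y^2(M-2s)}\Big)^j.$$

Choose y, and then η, so that for s ≤ ηn the first base is at most some $\rho_1<1$ and the second is at most 1/2. The sum over j is then $O(s\rho_1^s/n)$. Summing over the O(n) values of m and over $s>s_1$ gives $O(\sum_{s>s_1}s\rho_1^s)$, which tends to zero as $s_1\to\infty$.

Finally, take $\eta\le\delta_0$. Then (G1) excludes the traps with at most $s_1$ vertices, and those with more than 2s edges.

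(b) Put x = m/n. A trap S of size s contains a spanning tree and two more edges. There are at most $\binom ns s^{s+2}\le s^2(en)^s$ such subgraphs, and each is present with probability at most $(3x/n)^{s+1}$.

Given that it is present, the number of edges leaving S is hypergeometric with mean at least sx/2. For x ≥ 4d, Chernoff's bound shows that this number is at most (d−1)s with probability at most $e^{-sx/16}$. So $G_m$ has a trap of size at most n/2 with probability at most
$$\frac{3x}n\sum_{s\ge1}s^2\big(3ex\,e^{-x/16}\big)^s=O\big(x^2e^{-x/16}/n\big).$$
Now sum over m ≥ Cn. ∎

## 6. Proof of Theorem 1

Take $\delta_0$ from (G1) with $C=c_d$. Fix ε > 0, and take $\theta\le\delta_0$ as in Lemma 3. Call a cluster *large* if it has at least θn vertices. Let T be the first time at which there is a large cluster. By Lemma 3, $|\mathrm{cl}(G_m)|\le\varepsilon n^2$ for all m < T.

We show that statements 1–3 hold with probability 1 − O(ε) − o(1), where the implied constant depends only on d. Since ε is arbitrary, this suffices.

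**Step 1: $T\le m_1$, and $G_T$ is independent.** Let $g_m$ be the m-th edge. Let $\mathcal D_m$ be the event that at least $\delta_0n$ edges of $G_m$ lie in circuits of $G_m$. Circuits have minimum degree at least three. So by (G1), w.h.p. $\mathcal D_m$ holds for every $m\le m_1$ for which $G_m$ is dependent.

Given $G_m$ and $g_{m+1}$, the edge $g_m$ is uniform in $G_m$. Hence, for $m\le m_1$ and any event $\mathcal E$ determined by $(G_m,g_{m+1})$,
$$\Pr(\mathcal E\cap\mathcal D_m)\le\frac{c_d}{\delta_0}\Pr\big(\mathcal E,\ g_m\in\mathrm{cl}(G_{m-1})\big).\tag{5}$$

First take $m=m_1$ and $\mathcal E=\{T>m_1\}$. The right side of (5) is at most $3c_d\varepsilon/\delta_0$. By (G3) and (3), w.h.p. $f(V(K_{m_1}))>0$, so $G_{m_1}$ is dependent. Therefore $\Pr(T>m_1)=O(\varepsilon)+o(1)$.

Next take $\mathcal E=\{T=m+1\}$. Condition on a graph $G_{m-1}$ with no large cluster, and let b be the number of pairs whose addition creates one. Adding an edge of $\mathrm{cl}(G_{m-1})$ does not change this set of pairs. So
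$$\Pr\big(T=m+1,\ g_m\in\mathrm{cl}(G_{m-1})\mid G_{m-1}\big)\le\frac{\varepsilon n^2}{N-m+1}\cdot\frac b{N-m}\le3\varepsilon\Pr(T=m\mid G_{m-1}).$$
The events {T = m} are disjoint. Thus (5) gives
$$\sum_{m\le m_1}\Pr(T=m+1,\ \mathcal D_m)\le3c_d\varepsilon/\delta_0.\tag{6}$$

With probability 1 − O(ε) − o(1), therefore, $T\le m_1$ and $G_{T-1}$ is independent. The edge $g_T$ changes the closure, so $G_T$ is independent too.

**Step 2: $K_m$ is rigid for every m ≥ T.** Choose an integer $C>c_d$ so large that the probability in Lemma 8(b) is at most ε, and that w.h.p. $v(K_{Cn})>n/2$. By (G1), we may assume that there is no diamond up to time $m_2=\lceil n\log n\rceil$.

By Proposition 6, $T=c_dn/2+o(n)$, and a cluster of $G_T$ contains all but o(n) vertices of $K_T$. Lemmas 7 and 8(a) show that $K_T$ is rigid.

Suppose T < m ≤ Cn and $K_{m-1}$ is rigid. Then $K_{m-1}$ lies in a cluster of $G_m$. By the uniform form of (G2), this cluster misses only o(n) vertices of $K_m$. The same two lemmas show that $K_m$ is rigid.

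For $Cn<m\le m_2$, a cluster containing $K_{Cn}$ has more than n/2 vertices. So Lemmas 7 and 8(b) show that $K_m$ is rigid.

Finally, $K_{m_2}=G_{m_2}$ by (G1). From then on, the whole graph is rigid and equals its core.

**Step 3: T = τ, and statements 1 and 2 hold.** A rigid graph on s ≥ 4 vertices has at least 2s−3 ≥ 6s/5 edges. By (G1), such a subgraph of $G_m$ with m < T would have more than $\delta_0n$ vertices, and so would lie in a large cluster. Hence there is none.

If τ < T, then $K_\tau$ is independent and has at least $d\,v(K_\tau)-D$ edges. It is then rigid, which we have just excluded. Since $K_T$ is rigid, we also have τ ≤ T. Thus τ = T, and statement 1 follows.

By (R1), $K_m^+$ is rigid whenever $K_m$ is. So $K_\tau^+$ is minimally rigid. Its vertex set is sealed and has size at least $\delta_0n$. Moreover, $f(V(K_\tau^+))=-D$ and $\Phi(K_\tau^+)=0$. Lemma 5 gives $v(K_\tau^+)=(q+o(1))n$.

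**Step 4: statement 3 holds.** The rank formula follows from (1). It remains to show that a rigid subgraph F on at least four vertices lies in $K_m^+$. We may assume $m\le m_2$.

By (R1), deleting a vertex of degree at most d from a rigid graph leaves a rigid graph. If F had an empty core, such deletions would lead to a rigid graph on four vertices, which contains a diamond. So the deletions end at a nonempty core $K(F)\subseteq K_m$.

Each deleted vertex had degree exactly d, because rigid graphs on more than d vertices have minimum degree at least d. Reversing the deletions shows that $F\subseteq K_m^+$. This completes the proof of statements 1–3.

**Step 5: the limit law.** By statement 3, w.h.p. τ ≤ m holds exactly when $K_m\ne\emptyset$ and $f(V(K_m))\ge-D$. For $m=\lfloor c_dn/2+x\sqrt n\rfloor$, (G3) and (3) give
$$f(V(K_m))/\sqrt n\ \Rightarrow\ q^2x+Z_e-dZ_v,$$
where $(Z_v,Z_e)$ is taken at $c=c_d$. Hence $\Pr(\tau\le m)\to\Pr(N(0,\sigma_d^2)\le x)$, with
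$$\sigma_d^2=q^{-4}\,\mathrm{Var}(Z_e-dZ_v).\tag{7}$$
This is positive because the covariance matrix, which is given explicitly in [11], is nonsingular. ∎

## 7. Proof of Theorem 2

An increasing property that holds w.h.p. for random 2d-regular graphs also holds w.h.p. for random k-regular graphs, for each fixed k ≥ 2d. This is a standard consequence of contiguity [12, Chapter 9]. So we take k = 2d.

For fixed even j ≥ 0, let $\Omega_j$ be the set of graphs on [n] with j vertices of degree 2d−1, called *deficient*, and all other vertices of degree 2d. Give $\Omega_j$ the uniform measure. We use three facts.

- **(C1)** The set $\Omega_j$ contains at least an $e^{-O(n)}$ fraction of the graphs with dn − j/2 edges. W.h.p. the deficient vertices are pairwise nonadjacent. Both statements are immediate from the configuration model.

- **(C2)** Deleting a random edge from a random member of $\Omega_j$ gives a distribution within o(1), in total variation, of the uniform one on $\Omega_{j+2}$. Indeed, w.h.p. the result has j+2 pairwise nonadjacent deficient vertices, and each such graph arises in exactly $\binom{j+2}2$ ways.

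- **(C3)** There are $\delta_0,\beta>0$ such that w.h.p. every nonempty set of $s\le\delta_0n$ vertices spans fewer than 6s/5 edges, and at least βs − j edges leave every set of s ≤ n/2 vertices. For j = 0 these are the standard sparsity and expansion properties [3, 12]. The general case follows from (C2).

**Step 1: for fixed γ > 0, w.h.p. $G\in\Omega_j$ is rigid or cl(G) has maximum degree at most γn.** By (C1), taking L large, the conclusions of Lemma 4 hold w.h.p. in $\Omega_j$. By Lemma 4(b), we may suppose that G has a cluster A of size at least θn.

Apply Lemma 4(a) again, now with an arbitrarily small error parameter. It gives $e(G[A])\ge d|A|-o(n)$, so only o(n) edges leave A. By (C3), the complement S of A has size o(n).

Suppose S contains x deficient vertices and y others. Since A is sealed, their degrees in G[S] are at least 2 and at least 3, respectively. The deficient vertices are pairwise nonadjacent, so
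$$e(G[S])\ge\max\{2x,\ x+3y/2\}\ge6(x+y)/5.$$
By (C3), S is empty. Hence G is rigid, which proves Step 1.

Call G *typical* if it satisfies (C3) and the alternative in Step 1. Let $\mathrm{fl}(G)=dn-D-r(G)$, which is zero exactly when G is rigid. Let κ(G) be the number of *coloops* of G, that is, edges lying in no circuit of G.

**Step 2: switching.** Let j ≥ 2 and $\gamma<\delta_0/(8d)$. A *switch* of $G\in\Omega_j$ is a triple (b,a,b′) such that b is deficient, ab′ is an edge with neither end deficient, and ab is not an edge. It produces the graph
$$G'=G-ab'+ab\in\Omega_j.$$
The switch (b′,a,b) of G′ reverses it. Each graph has at most 2djn switches.

Suppose G is typical, dependent and not rigid. It has a circuit with at least $\delta_0n$ edges. Fix a deficient vertex b. Every switch with ab′ in this circuit and ab ∉ cl(G) raises the rank by one. The number of such switches is at least
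$$\delta_0n-2d\gamma n-2dj\ge\delta_0n/2.$$

Conversely, a switch lowers the rank only if the added edge is in the closure and the deleted edge is a coloop. So a typical nonrigid graph has at most 2djγn rank-lowering switches, and any graph G has at most 2jκ(G).

Reversal is a bijection between rank-raising and rank-lowering switches. If a rank-raising switch starts from a graph with fl ≥ 2, its reverse starts from a nonrigid graph. Double counting, with atypical graphs contributing o(1), gives
$$\tfrac{\delta_0}2\Pr(G\text{ dependent},\ \mathrm{fl}(G)\ge2)\le2dj\gamma+o(1),\tag{8}$$
$$\tfrac{\delta_0}2\Pr(G\text{ dependent},\ \mathrm{fl}(G)\ge1)\le2dj\gamma+\frac{2j\,\mathbb E\kappa(G)}n+o(1).\tag{9}$$
Since γ is arbitrary, the probability in (8) is o(1) for every fixed even j ≥ 2.

**Step 3: conclusion.** Every $G\in\Omega_2$ is dependent, since it has dn − 1 > dn − D edges. Delete two random edges from a random $G\in\Omega_2$. If both are coloops, the resulting graph is still dependent and has fl ≥ 2. By (C2), and (8) with j = 6, this event has probability o(1).

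Therefore $\mathbb E[\kappa(\kappa-1)]=o(n^2)$ in $\Omega_2$, and so $\mathbb E\kappa=o(n)$. Now (9) with j = 2 shows that a random member of $\Omega_2$ is w.h.p. rigid. By (C2), a random 2d-regular graph is w.h.p. rigid, even after a random edge is deleted. ∎
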